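\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand\F{\mathbb{F}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\BB{\mathbb{B}}
\newcommand\DD{\mathbb{D}}
\newcommand\G{\mathbf{G}}
\newcommand\g{\mathfrak{g}}
\newcommand\m{\mathfrak{m}}
\newcommand\n{\mathfrak{n}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cF{\mathcal{F}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\fS{\mathfrak{S}}
\newcommand\Fl{\mathrm{Fl}}
\newcommand\HT{\mathrm{HT}}
\newcommand\tH{\widetilde{H}}
\newcommand\tX{\widetilde{X}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Ad}{Ad}

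\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Mod $p$ cohomology of Shimura varieties]{Mod $p$ cohomology of Shimura varieties via locally analytic characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any Shimura variety of Hodge type and dimension $n$ and any $j\geq 1$, we prove that completed homology in degree $n-j$ has codimension at least $2j+1$, with coefficients in $\F_p$ as well as in $\Z_p$. Calegari--Emerton had conjectured the bound $j+1$. We also show that mod $p$ completed homology is finite in a range of degrees given by the real rank, and that the mod $p$ Betti numbers of arithmetic ball quotients satisfy the Sarnak--Xue bound in $p$-power congruence towers. All of this follows from a bound on the singular support of completed homology, which is a set of Higgs fields on the Fargues--Fontaine curve.
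\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix a prime $p$ throughout.

\subsection{Motivation and background}

In a tower of congruence covers of a Shimura variety of dimension $n$, only the Betti number in degree $n$ grows as fast as the volume. With rational coefficients, the growth in lower degrees is a question about automorphic representations. It is the subject of a conjecture of Sarnak--Xue \cite{SX}, and strong bounds have been obtained from the endoscopic classification, see for instance \cite{Mar}, \cite{MS}. These methods do not see torsion classes.

In a $p$-power tower, $p$-torsion is controlled by the completed homology groups, which are finitely generated modules over an Iwasawa algebra. Calegari--Emerton conjectured in \cite[Conj.\ 1.5]{CE} that they vanish above degree $n$ and have codimension strictly greater than $j$ in degree $n-j$ for $j\geq 1$. Scholze proved vanishing above degree $n$ for cohomology with compact support, and deduced the non-strict inequality, for Shimura varieties of Hodge type in \cite[\S IV.2]{Torsion}. Hansen--Johansson extended this to pre-abelian type in \cite{HJ}. To our knowledge, the strict inequality has remained open in general.

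Finer information has come from locally analytic vectors. By the geometric Sen theory of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC1}, \cite{RC2}, locally analytic functions at infinite level satisfy differential equations described by the Hodge--Tate period map. Lan--Pan \cite{LP} use them to prove vanishing results for rational completed cohomology, and Pan \cite{PanH} has recently studied the completed cohomology of Hilbert modular varieties below the middle degree, including its dimension. These differential equations involve the action of the Lie algebra, so they only make sense after inverting $p$.

Locally analytic representations also exist in characteristic $p$, by work of Berger--Rozensztajn \cite{BR}, Porat \cite{Por} and Hauck \cite{Hau}, and it is suggested in \cite{Hau} that they should lead to new tools for the mod $p$ cohomology of Shimura varieties. The obstacle is that they carry no action of the Lie algebra. In this paper we show that the \emph{symbols} of the differential equations of geometric Sen theory nevertheless survive in characteristic $p$, and that they give one constraint for each untilt of the coefficient field.

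\subsection{Main results}

Let $\G/\Q$ be the derived group of a Shimura datum of Hodge type, let $D$ be its symmetric domain, and put $n\coloneqq\dim_{\mathbb C}D$, $d\coloneqq\dim\G$ and $\g\coloneqq\operatorname{Lie}\G_{\Q_p}$. Let $\Gamma\subseteq\G(\Q)$ be a congruence subgroup, not necessarily cocompact, and let $\Gamma(p^m)$ be its principal congruence subgroups with respect to some faithful representation. The completed homology
\[
\tH_i\coloneqq\varprojlim_m H_i(\Gamma(p^m),\F_p)
\]
is a finitely generated $\F_p[\![K]\!]$-module for any small compact open $K\subseteq\G(\Q_p)$. It has a dimension $\dim\tH_i\leq d$, and its codimension is $d-\dim\tH_i$.

\begin{introthm}\label{thm:A}
For $i<n$, the module $\tH_i$ has codimension at least $2(n-i)+1$, and so does the $\Z_p[\![K]\!]$-module $\varprojlim_m H_i(\Gamma(p^m),\Z_p)$. In particular, the codimension inequality conjectured by Calegari--Emerton holds for $\G$. Moreover,
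\[
\dim_{\F_p}H^i(\Gamma(p^m),\F_p)\ll p^{m(d-2(n-i)-1)}\;.
\]
\end{introthm}

In low degrees much more is true.

\begin{introthm}\label{thm:B}
Assume that $\G$ is almost simple over $\Q$ and that one of the following holds:
\begin{enumerate}[label=(\arabic*)]
\item some simple factor of $\G_\R$ has real rank greater than $i$;
\item $\g$ is simple over $\Q_p$ and $\G_\R$ has real rank greater than $i$.
\end{enumerate}
Then $\tH_i$ is finite, and $\dim_{\F_p}H^i(\Gamma(p^m),\F_p)$ is bounded independently of $m$.
\end{introthm}

This is a torsion analogue of the vanishing theorems below the real rank in \cite[Ch.\ V]{BW}. Part (1) applies to $\mathrm{Sp}_{2g}$ for $i<g$ and to all congruence lattices in $\mathrm{SU}(a,b)$ for $i<\min(a,b)$. Part (2) applies to Hilbert modular and quaternionic Shimura varieties for all $i<n$, provided that the totally real field has only one place above $p$; the Hilbert modular case should be compared with \cite{PanH}. For $i=1$ the conclusion is predicted by the congruence subgroup conjecture, which is open for many of these groups.

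For ball quotients, the method gives the exponent that is known from automorphic forms.

\begin{introthm}\label{thm:C}
Assume that $\G$ is almost simple over $\Q$ and that $\G(\R)\cong\mathrm{SU}(N-1,1)\times\mathrm{SU}(N)^{f-1}$. For $i<N-1$, we have $\dim\tH_i\leq fNi$ and
\[
\dim_{\F_p}H^i(\Gamma(p^m),\F_p)\ll[\Gamma:\Gamma(p^m)]^{Ni/(N^2-1)}\;.
\]
\end{introthm}

Sarnak--Xue conjectured the larger exponent $i/(N-1)+\epsilon$ for rational coefficients. The exponent $Ni/(N^2-1)+\epsilon$ was obtained for $L^2$-cohomology by Marshall--Shin \cite{MS} from the endoscopic classification for inner forms of unitary groups, and for $N=3$ the exponent $3/8$ cannot be improved, see \cite{Mar}. Theorem \ref{thm:C} is restricted to $p$-power levels, but it includes torsion, makes no assumption on $p$, and does not use the trace formula.

Theorems \ref{thm:A}--\ref{thm:C} extend to abelian type, see Remark \ref{rem:small}. We do not treat the remaining Shimura varieties.

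All three theorems come from a single geometric statement. Let $F\coloneqq\mathbb C_p^\flat$ and write $K=\exp L$ for a lattice $L\subseteq\g$. To a finitely generated $\F_p[\![K]\!]$-module $M$ we attach a \emph{singular support} $\Sing(M)$, which records the $h$-analytic vectors in the dual of $M$ in the limit $h\rightarrow\infty$. Its points are continuous characters $\chi:L\rightarrow 1+\m_{F'}$ with values in extensions $F'$ of $F$; such characters are locally analytic in the sense of \cite{Por}, \cite{Hau}. Now $1+\m_{F'}$ is the space of sections of $\cO(1)$ on the Fargues--Fontaine curve $\cX_{F'}$, so $\chi$ is the same thing as a Higgs field
\[
\phi_\chi\coloneqq\log[\chi]\in H^0(\cX_{F'},\g^*\otimes\cO(1))\;.
\]
On the other hand, let $\Fl/\overline\Q$ be the compact dual of $D$. Through the Killing form, any $\xi\in\g^*$ defines a vector field on $\Fl$, whose zero locus we call $\Fl^\xi$. Let $\fS_j\subseteq\g^*$ be the closed cone of those $\xi$ whose zero locus has dimension at least $j$ on $\Fl$ and on each Galois conjugate of $\Fl$. It is defined over $\Q$.

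\begin{introthm}\label{thm:D}
For small $\Gamma$ in the sense of \S\ref{sect:shimura} and every $\chi\in\Sing(\tH_{n-j})$, the Higgs field $\phi_\chi$ takes values in $\fS_j$.
\end{introthm}

The main step is a vanishing theorem for the rank one local systems defined by $\chi$ on the covers of level $p^m$, uniformly in $m$. It is modelled on the generic vanishing theorem of Green--Lazarsfeld \cite{GL}, with the geometric Sen morphism in the role of the derivative of the Albanese map. A perfectoid approach to generic vanishing on abelian varieties appears in \cite{BSS}. Theorem \ref{thm:A} needs only one point of the curve. For Theorem \ref{thm:C} we use the whole curve and adapt the argument of Laumon and Ginzburg \cite{Lau}, \cite{Gin} that the global nilpotent cone is isotropic. The idea of constraining $\gr M$ by letting the radius of analyticity shrink has been used in characteristic zero in \cite{AW}, \cite{DPS} and \cite{Sor}, and Higgs bundles on the Fargues--Fontaine curve are studied from a different angle in \cite{Fong}.

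\subsection{Organisation of the paper}

Singular support is defined in \S\ref{sect:ss}, where we show that it detects the dimension of a module. In \S\ref{sect:discs}, we study the line bundles attached to characters on small polydiscs; this is our substitute for Sen theory in characteristic $p$. The vanishing theorem and Theorem \ref{thm:D} are proved in \S\ref{sect:shimura}. We then bound the dimension of Hitchin fibres on the Fargues--Fontaine curve in \S\ref{sect:higgs} and deduce Theorems \ref{thm:A}--\ref{thm:C} in \S\ref{sect:appl}.

\subsection*{Notations and conventions}

We fix a pseudouniformiser $\pi$ of $F=\mathbb C_p^\flat$. The letters $F',F_1,\dots$ denote complete algebraically closed extensions of $F$, and $\td(F_2/F_1)$ is the transcendence degree of the extension of \emph{residue} fields. It is additive in towers and unchanged by untilting, and it is at most $1$ if $F_2$ is the completed algebraic closure of a simple extension of $F_1$. The letters $\varpi,\varpi_0$ denote nonzero elements of $\cO_F$, and ``almost'' refers to $\m_F$. For an untilt $C$ of $F$, we fix $\epsilon=(1,\zeta_p,\dots)\in F$ and use it to trivialise Tate twists.

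On an adic space or diamond over $C$, we write $\cO^{\flat+}/\varpi$ for the reduction of the tilted integral structure sheaf. It is an \'etale sheaf, and the usual results about $\cO^+/p$ apply to it by d\'evissage. We use the following fact repeatedly. If $\cF$ is a local system tensored with $\cO^{\flat+}/\varpi$, possibly extended by zero from a Zariski open subset, then the stalks of its higher direct images along a qcqs map are almost the cohomology groups of the fibres over geometric points of rank one. So if $\varpi_0$ kills the cohomology of all these fibres, then $\varpi_0^{i+1}$ almost kills $H^i(\cF)$ by the Leray spectral sequence.

\section{Singular support}\label{sect:ss}

Let $L$ be a $\Z_p$-Lie algebra with basis $y_1,\dots,y_d$ such that $[L,L]\subseteq p^2L$. Put $K\coloneqq\exp L$ and $K_m\coloneqq\exp(p^mL)$. For $k\leq m$, the map $y\mapsto\exp(p^my)$ identifies $L/p^k$ with the group $K_m/K_{m+k}$. In this way, a character $\chi$ of $L/p^m$ defines a character $\chi_m$ of $K_m$.

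Let $\Omega\coloneqq\F_p[\![K]\!]$ and $\Omega_m\coloneqq\F_p[\![K_m]\!]$, and filter $\Omega$ by the powers of its maximal ideal $\m$. Then $\gr\Omega=\F_p[Y_1,\dots,Y_d]$, where $Y_a$ is the symbol of $b_a\coloneqq\exp(y_a)-1$, see \cite[Ch.\ 7]{DDMS}. Hence the Artin--Rees lemma holds for finitely generated $\Omega$-modules $M$, and $\dim M\coloneqq\dim\gr M$ equals $d$ minus the grade of $M$, see \cite{LvO}.

Let $A^+\coloneqq\cO_F\langle Y_1,\dots,Y_d\rangle$ and $A\coloneqq A^+[1/\pi]$. We regard the Berkovich polydisc $\DD$ of $A$ as a space of characters of $L$, the universal one being $y_a\mapsto 1+\pi Y_a$. Modulo any $\varpi$, the universal character is trivial on $p^mL$ for large $m$, and so gives a ring map $\Omega_m\rightarrow A^+/\varpi$.

For a finitely generated $\Omega$-module $M$, put
\[
M_{(m)}\coloneqq\sum_{\nu\geq0}\pi^{-\nu/p^m}\cO_F\otimes\m^\nu M\subseteq F\otimes_{\F_p}M\;.
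\]
This is a module over the ring $\Omega_{(m)}$. The commutators of the elements $b_a^{p^m}=\exp(p^my_a)-1$ lie in $\m^{p^{2m}}$. Thus, for $m$ large in terms of $\varpi$, we obtain a ring map
\[
A^+/\varpi\rightarrow\Omega_{(m)}/\varpi\;,\qquad Y_a\mapsto\pi^{-1}b_a^{p^m}\;,
\]
which is compatible with the maps from $\Omega_m$ to both sides.

\begin{rem}
Up to completion and a shift of the index, $\Omega_{(m)}[1/\pi]$ is the algebra $D_{m\text{-an}}$ of $m$-analytic distributions on $K$ from \cite{Por} and \cite[\S4]{Hau}, with coefficients extended from $\F_p(\!(\pi)\!)$ to $F$. The next definition is therefore a semiclassical limit of the theory of locally analytic vectors in characteristic $p$. We will only need the explicit description above.
\end{rem}

\begin{defi}
For $g\in A^+$, let $|g|_M$ be the infimum of all $|\varpi|$ such that $g$ kills $M_{(m)}/\varpi$ for all large $m$. The \emph{singular support} of $M$ is
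\[
\Sing(M)\coloneqq\{\chi\in\DD:|g(\chi)|\leq|g|_M\text{ for all }g\in A^+\}\;.
\]
\end{defi}

Since $M_{(m)}$ is torsionfree over $\cO_F$, the function $|\cdot|_M$ extends to a bounded $F$-algebra seminorm on $A$, and $\Sing(M)$ is the Berkovich spectrum of the corresponding completion of $A$. For $\chi\in\DD$, let $F_\chi$ be a completed algebraic closure of the residue field of $\chi$.

\begin{prop}\label{prop:dim}
If $M\neq0$, there is some $\chi\in\Sing(M)$ with $\td(F_\chi/F)\geq\dim M$.
\end{prop}
\begin{proof}
Let $\mathfrak q\subseteq\overline\F_p[Y]$ be the generic point of a component of dimension $\dim M$ of the support of $\overline\F_p\otimes\gr M=M_{(m)}/\m_F$. Take $g\in A^+$ whose reduction $\bar g$ is not in $\mathfrak q$. It acts on $M_{(m)}/\m_F$ as $\bar g(Y_1^{p^m},\dots,Y_d^{p^m})$. This operator is not nilpotent, because the support is defined over $\F_p$ and so its points are permuted by Frobenius. Hence $|g^\nu|_M=1$ for all $\nu$, and the spectral radius formula \cite[Thm.\ 1.3.1]{Ber} gives a point of $\Sing(M)$ at which $|g|=1$. Such elements $g$ are closed under multiplication, so by compactness there is one $\chi\in\Sing(M)$ that works for all of them. The kernel of the map from $\overline\F_p[Y]$ to the residue field of $F_\chi$ is then contained in $\mathfrak q$.
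\end{proof}

We will often meet families of $\cO_F$-modules $N_{\varpi,m}$ which are defined for all $\varpi$ and all $m$ large in terms of $\varpi$. We call such a family \emph{negligible} if there is one $\varpi_0$ such that, for every $\varpi$, we have $\varpi_0N_{\varpi,m}=0$ for all large $m$. Negligible families are stable under subquotients and extensions.

\begin{lem}\label{lem:compare}
Let $Q_\bullet$ be a bounded complex of finite free $\Omega$-modules. The families of $A^+$-modules $H_i(A^+/\varpi\otimes_{\Omega_m}Q_\bullet)$ and $H_i(Q_\bullet)_{(m)}/\varpi$ are isomorphic modulo negligible families.
\end{lem}
\begin{proof}
The monomials $b^\alpha$ with $0\leq\alpha_a<p^m$ form a basis of $\Omega$ over $\Omega_m$. The elements $\pi^{-|\alpha|/p^m}b^\alpha$ form a basis of $\Omega_{(m)}/\varpi$ over $A^+/\varpi$: by flatness over $\cO_F/\varpi$ this can be checked modulo $\pi^{1/p^m}$, where it is a statement about $\gr\Omega$. So the kernel and cokernel of the map of bimodules $A^+/\varpi\otimes_{\Omega_m}\Omega\rightarrow\Omega_{(m)}/\varpi$ are killed by $\pi^d$, and we may replace the first family by $H_i(Q_{\bullet,(m)}/\varpi)$.

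It remains to see that $M\mapsto M_{(m)}/\varpi$ is exact modulo negligible families. The functor $M\mapsto M_{(m)}$ preserves injections and surjections. Applied to a short exact sequence, it gives a complex of torsionfree $\cO_F$-modules whose middle homology is killed by $\pi^{c/p^m}$, where $c$ is an Artin--Rees constant for the submodule. The assertion follows by reducing modulo $\varpi$.
\end{proof}

Let $C$ be an untilt of $F$. The perfectoid algebra $F\langle Y^{1/p^\infty}\rangle$ has an untilt $A^\sharp$ over $C$, whose Berkovich spectrum is again $\DD$.

\begin{prop}\label{prop:criterion}
Let $Q_\bullet$ be as above and let $h\in A^\sharp$. Assume that, for every rational subset $\Spa(R,R^\circ)$ of $\Spa(A^\sharp,A^{\sharp\circ})$ on which $h$ is invertible, the family $H_i(R^{\flat\circ}/\varpi\otimes_{\Omega_m}Q_\bullet)$ is negligible. Then $h$ vanishes on $\Sing(H_i(Q_\bullet))$.
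\end{prop}
\begin{proof}
Put $M\coloneqq H_i(Q_\bullet)$ and let $\chi\in\DD$ satisfy $h(\chi)\neq0$. By the approximation lemma \cite[Cor.\ 6.7]{Perf}, there are $g\in F\langle Y^{1/p^\infty}\rangle$ and $\lambda\in F^\times$ such that $|g(\chi)|>|\lambda|$ and $h$ is invertible on $\Spa(R,R^\circ)\coloneqq\{|g|\geq|\lambda|\}$. After perturbing $g$, raising $g$ and $\lambda$ to a $p$-th power and rescaling, we may assume that $g\in A^+$ has Gauss norm $1$.

Let $B^+\coloneqq A^+\langle U\rangle/(\lambda-gU)$. The Banach algebra $R^\flat$ is the completed direct sum of the modules $Y^\alpha B^+[1/\pi]$ for $\alpha\in(\Z[1/p]\cap[0,1))^d$, and $R^{\flat\circ}$ is bounded in it. So there is a $B^+$-linear map $R^{\flat\circ}\rightarrow B^+$ whose restriction to $B^+$ is a nonzero scalar, and hence $H_i(B^+/\varpi\otimes_{\Omega_m}Q_\bullet)$ is negligible. As $\lambda-gU$ has Gauss norm $1$, it is a nonzerodivisor in $(A^+/\varpi)[U]$. The resulting long exact sequence and Lemma \ref{lem:compare} show that the cokernel of $\lambda-gU$ on $(M_{(m)}/\varpi)[U]$ is negligible, say killed by $\varpi_0$.

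For $x\in M_{(m)}/\varpi$, we can thus write $\varpi_0x=(\lambda-gU)\sum_\nu x_\nu U^\nu$. Comparing coefficients gives $\varpi_0g^\nu x=\lambda^{\nu+1}x_\nu$. Taking $\varpi=\lambda^{\nu+1}$, we find $|\varpi_0g^\nu|_M\leq|\lambda|^{\nu+1}$ for all $\nu$. Therefore $|g|\leq|\lambda|$ on $\Sing(M)$, and $\chi\notin\Sing(M)$.
\end{proof}

Finally, we recall why dimension controls growth.

\begin{lem}\label{lem:growth}
For every $a\geq0$, we have $\dim_{\F_p}H_a(K_m,M)\ll p^{m\dim M}$.
\end{lem}
\begin{proof}
By a filtered free resolution of $M$, the left-hand side is at most the dimension of the Koszul homology of $Y_1^{p^m},\dots,Y_d^{p^m}$ on $\gr M$. After extending scalars and changing coordinates linearly, $\gr M$ is finite over the polynomial ring in $Y_1,\dots,Y_e$, where $e=\dim M$. A finite free resolution over this ring shows that the Koszul homology of $Y_1^{p^m},\dots,Y_e^{p^m}$ has dimension $O(p^{me})$. Each further variable at most doubles the total dimension.
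\end{proof}

\section{Line bundles on small polydiscs}\label{sect:discs}

From now on, we assume that $L$ is a Lie subalgebra of $p^2M_N(\Z_p)$ for some $N$. Fix an untilt $C$ of $F$, let $C'/C$ be any complete algebraically closed extension, and let $\BB$ be the closed unit polydisc over $C'$ with coordinates $t_1,\dots,t_n$. No constant in this section depends on $C'$. For a continuous character $\chi:L\rightarrow1+\m_{C'^\flat}$, we write
\[
\xi_\chi\coloneqq\log\chi^\sharp\in\g^*\otimes C'\;.
\]

A pro-\'etale torsor $\cP\rightarrow\BB$ is \emph{pointed} if it comes with a $C'$-point $x$ above the origin. By Kummer theory, pointed $\Z/p^k$-torsors are classified by units $u\in\cO(\BB)^\times$ with $u(0)=1$ modulo $p^k$-th powers. If $\cP$ is a pointed $K_m$-torsor and $k\leq m$, the $L/p^k$-torsor $\cP/K_{m+k}$ thus gives units $u_1,\dots,u_d$, and
\[
\kappa_k(\cP)\coloneqq\sum_a y_a\otimes\mathrm d\log u_a
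\]
is a well-defined integral $L$-valued $1$-form modulo $p^k$. Whenever $\cP$ is a pointed $K$-torsor and $\cP/K_m$ is trivial, we write $\cP_m$ for the $K_m$-subtorsor containing $x$.

\begin{lem}\label{lem:split}
There is a constant $c_1$ such that, for every pointed $K$-torsor $\cP\rightarrow\BB$ and every $m\geq3$, the torsor $\cP/K_m$ is trivial over $p^{m+c_1}\BB$.
\end{lem}
\begin{proof}
We prove by induction that, in addition, $\kappa_2(\cP_m)=0$ on $p^{m+c_1}\BB$, which we identify with $\BB$ by rescaling. A unit with $u(0)=1$ is congruent to $1$ modulo $p^3$ on $p^3\BB$, so it is a $p$-th power there. Hence $\cP/K_5$ is trivial over $p^{15}\BB$, which settles the case $m=3$ with $c_1=12$.

For the induction step, let $u_a$ be the units describing $\cP_m/K_{m+3}$. We have $\mathrm d\log u_a\equiv0$ modulo $p^2$, so the coefficient of $t^\alpha$ in the formal series $\log u_a$ lies in $p^2|\alpha|^{-1}\cO_{C'}$, where $|\alpha|=\sum\alpha_i$. After shrinking the polydisc by the factor $p$, we therefore have $u_a=\exp(p^3w_a)$ with $w_a$ integral. Thus $\cP_m/K_{m+1}$ becomes trivial, and $\cP_{m+1}/K_{m+3}$ is described by the units $\exp(p^2w_a)$. Their logarithmic derivatives vanish modulo $p^2$.
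\end{proof}

Next, we relate $\kappa_k$ to the geometric Sen morphism of \cite{Pan}, \cite{RC1}. For a pro-\'etale $K$-torsor $\cP$ on a smooth rigid space, this is a linear map $\theta$ from the tangent bundle to $\g\otimes\widehat\cO$, defined on $\cP$ and compatible with pullback. We write $\theta_x$ for its value at a point $x$. We only need its description on the circle $\T=\{|T|=1\}$. Let $\T_\infty\rightarrow\T$ be the $\Z_p$-torsor of $p$-power roots of $T$, with generator $\gamma$. If $\cP\rightarrow\T$ is a $K_m$-torsor with $m$ large and $B$ is the ring of functions on the affinoid perfectoid space $\cP\times_\T\T_\infty$, there are matrices $Z\in1+p^{m-c}M_N(B^\circ)$ and $\Theta\in p^{m-c}M_N(\cO^+(\T))$ with
\begin{equation}\label{eq:sen}
h(Z)=h^{-1}Z\quad(h\in K_m)\;,\qquad\gamma(Z)=Z\exp\Theta\;,\qquad\theta(T\partial_T)=Z\Theta Z^{-1}\;,
\end{equation}
up to a choice of sign that will not matter. The constant $c$ and the lower bound on $m$ are absolute. This is the decompletion of small generalised representations, see \cite[\S3]{Fal}: one constructs $Z$ by successive approximation, and the only losses come from almost purity and from inverting $\gamma-1$ on the non-integral powers of $T$, which costs at most $\zeta_p-1$.

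\begin{lem}\label{lem:sen}
There is a constant $c_2$, depending only on $L$, such that every pointed $K_m$-torsor $\cP\rightarrow\BB$ satisfies $\kappa_k(\cP)(0)\equiv p^{-m}\theta_x$ modulo $p^{k-c_2}$ for $c_2\leq k\leq m$.
\end{lem}
\begin{proof}
Pull back along the maps $\T\rightarrow\BB$ given by $t_a=T-1$ and $t_b=0$ for $b\neq a$. It then suffices to prove the corresponding congruence on $\T$. The group $H^1(\T,\cO^+/p^k)$ is almost the cokernel of $\gamma-1$ on $\cO_{C'}\langle T^{\pm1/p^\infty}\rangle/p^k$. Discarding the non-integral powers of $T$ gives a linear map $\mathrm{tr}$ from it to $\cO^+(\T)/p^k$, in the almost category. This map sends the Kummer class of a unit $u$ to $T\partial_T u/u$. Indeed, with coefficients in $\widehat\cO$ this is \cite[Lem.\ 3.24]{Survey}, and it follows with coefficients in $\widehat\cO^+$ because $\cO^+(\T)$ is torsionfree. So $\mathrm{tr}$ sends the class of $\cP/K_{m+k}$ to $\kappa_k(\cP)(T\partial_T)$.

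On the other hand, put $z\coloneqq p^{c-m}(Z-1)\in M_N(B^\circ)$. For $\sigma=(\exp(p^my),\gamma^e)$, equation \eqref{eq:sen} gives
\[
\sigma(z)-z\equiv p^c(-y+ep^{-m}\Theta)\pmod{p^{m-c'}}
\]
with $c'$ absolute. So $\mathrm{tr}$ sends the same class to $p^{-m}\Theta$, modulo $p^{k-c''}$ with $c''$ absolute. Finally, $Z\Theta Z^{-1}\equiv\Theta$ modulo $p^{2m-2c}$.
\end{proof}

Our model computation is the following. For $\lambda\in1+\m_{C'^\flat}$, let $\mathcal L_\lambda$ be the invertible $\cO^{\flat+}$-module on $\BB$ obtained from the Kummer $\Z_p$-torsor of $\exp(p^2t_1)$ and the character $1\mapsto\lambda$.

\begin{lem}\label{lem:model}
For every $\eta>0$, there is some $\varpi_0$ which kills $H^*(\BB,\mathcal L_\lambda/\varpi)$ for all $\varpi$ and all $\lambda$ with $|\log\lambda^\sharp|\geq\eta$.
\end{lem}
\begin{proof}
Projecting to the last $n-1$ coordinates reduces us to $n=1$. The homomorphism $v\mapsto\log v^\sharp$ kills $\epsilon^{\Q_p}$, and it is continuous at $1$ uniformly in $C'$. So there is some $\eta'>0$, depending only on $\eta$, with $|\lambda\epsilon^a-1|\geq\eta'$ for all $a\in\Q_p$.

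The function $T=\exp(p^2t_1)$ identifies $\BB$ with a rational subset of $\T$ defined over $C$. Its preimage in $\T_\infty$ tilts to the base change of the perfection of a rational subset $\Spa(R,R^\circ)$ of the circle over $F$. Here the coordinate $S=T^\flat$ satisfies $\gamma(S)=\epsilon S$. By almost acyclicity of affinoid perfectoid spaces, it is enough to show that $\lambda\gamma-1$ is invertible on $R^{\mathrm{perf}}\widehat\otimes_FC'^\flat$, with inverse bounded in terms of $\eta'$.

Choose a power $q$ of $p$ such that $\gamma^q-1$ has norm at most $1/2$ on $R$ for the supremum norm. It then has norm at most $2^{-p^k}$ on the subalgebra $R^{p^k}$, and we choose $k$ such that $2^{-p^k}<\eta'^q$. As $R$ is \'etale over the circle, there is a decomposition of Banach spaces
\[
R^{\mathrm{perf}}=\widehat{\bigoplus}_{a\in\Z[1/p]\cap[0,p^k)}S^aR^{p^k}\;.
\]
On the summand indexed by $a$, the operator $(\lambda\gamma-1)^q=\lambda^q\gamma^q-1$ differs from the scalar $(\lambda\epsilon^a-1)^q$ by an operator of norm less than $\eta'^q$. So it has an inverse of norm at most $\eta'^{-q}$ on each summand.
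\end{proof}

\begin{prop}\label{prop:disc}
Fix $r<1$ and $\eta>0$. There are an integer $c$, an element $\varpi_0$ and, for every $\varpi$, an integer $m(\varpi)$ with the following property. Let $\cP\rightarrow\BB$ be a pointed $K$-torsor and let $\chi:L\rightarrow1+\m_{C'^\flat}$ be a continuous character with
\[
|\chi-1|\leq r\;,\qquad\max_a|\xi_\chi(\theta_x(\partial/\partial t_a))|\geq\eta\;.
\]
Then, for $m\geq m(\varpi)$, the torsor $\cP/K_m$ is trivial over $p^{m+c}\BB$, and $\varpi_0$ kills
\[
H^*\bigl(p^{m+c}\BB,\;\cP_m\times^{\chi_m}\cO^{\flat+}/\varpi\bigr)\;.
\]
\end{prop}
\begin{proof}
Write $\xi\coloneqq\xi_\chi$, and note that its norm is bounded in terms of $r$. Choose $k$ so large that $\chi$ is trivial on $p^kL$ modulo $\varpi$ and that $|p^{k-c_2}|\,\|\xi\|<|p^{c_1}|\eta$, and let $m\geq k$. On $p^{m+c_1}\BB$, rescaled to the unit polydisc, let $u_a$ be the units describing $\cP_m/K_{m+k}$, and consider
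\[
w\coloneqq\sum_a\xi(y_a)\log u_a\;.
\]
By Lemma \ref{lem:sen}, the linear part of $w$ has norm at least $|p^{c_1}|\eta$. After shrinking by $p^3$, the series $w$ converges and is bounded by $\|\xi\|$. So, for some $c\geq c_1+3$ depending only on $r$ and $\eta$, the linear part of $w$ strictly dominates the higher terms on $p^{m+c}\BB$. We can therefore choose new coordinates identifying $p^{m+c}\BB$ with $\BB$ in which $w=\beta t_1$, where $|\beta|$ is bounded below in terms of $r$ and $\eta$.

Let $\mathcal L$ be the invertible $\cO^{\flat+}$-module attached to $\chi$ and to the Kummer $L$-torsor of the $u_a$. The sheaf in the statement is $\mathcal L/\varpi$. Choose $\lambda\in1+\m_{C'^\flat}$ with $\log\lambda^\sharp=\beta/p^2$. By Lemma \ref{lem:model}, it suffices to prove that $\mathcal L\cong\mathcal L_\lambda$.

For this, recall the following facts about the relative Fargues--Fontaine curve of a perfectoid space over $C$ from \cite[\S II.2]{FS}. The map $v\mapsto\log[v]$ identifies $1+\cO^{\flat\circ\circ}$ with the sections of $\cO(1)$, the value of $\log[v]$ along the given untilt is $\log v^\sharp$, and the divisor of $\log[\epsilon]$ is this untilt. On the product of our two Kummer torsors, we have tautological sections $u_a^\flat$ and $T^\flat$ of $1+\cO^{\flat\circ\circ}$, where $T=\exp(p^2t_1)$. The section
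\[
\sum_a\log[\chi(y_a)]\,\log[u_a^\flat]-\log[\lambda]\,\log[T^\flat]
\]
of $\cO(2)$ has value $w-\beta t_1=0$ along the untilt. It is therefore equal to $\log[\epsilon]\log[v]$ for a unique $v\in1+\cO^{\flat\circ\circ}$. An element $(y,e)\in L\times\Z_p$ changes this section by $\log[\epsilon]\log[\chi(y)\lambda^{-e}]$, so it multiplies $v$ by $\chi(y)\lambda^{-e}$. Multiplication by $v$ is the desired isomorphism.
\end{proof}

\section{Generic vanishing for Shimura varieties}\label{sect:shimura}

We return to the setting of the introduction, so that $\G$ is the derived group of some $\G'\subseteq\mathrm{GSp}_{2g}$. We call $\Gamma$ \emph{small} if $\Gamma=\G'(\Q)_+\cap K^pK_p$ for a sufficiently small level $K^pK_p$. Then $\Gamma\backslash D$ is a connected component of a Shimura variety of Hodge type. The closure of $\Gamma$ in $\G(\Q_p)$ is open, and shrinking $K_p$ does not change $\tH_i$. So we may assume that this closure is a principal congruence subgroup $K=\exp L$ as in \S\ref{sect:discs}. Put $X_m\coloneqq(\Gamma\cap K_m)\backslash D$. A finite CW model of $X_0$ gives a bounded complex $Q_\bullet$ of finite free $\Omega$-modules such that $H_i(Q_\bullet)=\tH_i$ and such that $N\otimes_{\Omega_m}Q_\bullet$ computes $H_*(X_m,N)$ for every discrete $\Omega_m$-module $N$.

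\begin{rem}\label{rem:small}
Any congruence subgroup $\Gamma$ contains a small normal subgroup $\Gamma'$ of finite index. The same is true, up to isogeny, for the groups that uniformise Shimura varieties of abelian type. The finite group $\Delta=\Gamma(p^m)/\Gamma'(p^m)$ is independent of $m\gg0$, and there is a spectral sequence $H_a(\Delta,\tH_b(\Gamma'))\Rightarrow\tH_{a+b}(\Gamma)$, as well as one at each finite level. Since the bounds in Theorems \ref{thm:A}--\ref{thm:C} are monotone in $i$, it suffices to prove them for small $\Gamma$.
\end{rem}

Fix an untilt $C$ of $F$ and an embedding $\overline\Q\rightarrow C$, and use it to regard the $X_m$ and their minimal compactifications $X_m^*$ as adic spaces over $C$. Let $\tX\rightarrow X_0$ be the resulting $K$-torsor. The Hodge--Tate filtration defines a map $\pi_\HT$ from $\varprojlim_m|X_m^*|$ to the Lagrangian Grassmannian, and on $\tX$ it factors through the flag variety $\Fl$, see \cite{Torsion} and \cite[\S2]{CS}. (Depending on conventions, this is the compact dual or its complex conjugate, which makes no difference to $\fS_j$.) For $y\in\Fl$, let $\n_y$ be the nilradical of the corresponding parabolic subalgebra, so that
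\[
\Fl^\xi=\{y\in\Fl:\xi|_{\n_y}=0\}\;.
\]
We need two properties of $\pi_\HT$.

\begin{enumerate}[label=(HT\arabic*)]
\item\label{ht1} Let $W\subseteq\Q_p^{2g}$ be a Lagrangian subspace. The affine space of Lagrangians transverse to $W$ is exhausted by concentric closed polydiscs whose preimages under $\pi_\HT$ come from affinoid open subsets of $X_m^*$ for large $m$. For one polydisc in the Siegel case, this is \cite[Thm.\ III.3.18]{Torsion}. The others are its translates under $\mathrm{GSp}_{2g}(\Q_p)$, and $X_m^*$ is finite over the minimal compactification of a Siegel variety.
\item\label{ht2} On the tower over a smooth toroidal compactification $\overline X_m$, the geometric Sen morphism extends to an isomorphism from the logarithmic tangent bundle onto $\pi_\HT^*\n$, see \cite[\S4.2]{RC2}. By quasicompactness, this has the following consequence. If $\tau_1,\dots,\tau_n$ is a basis of logarithmic vector fields on an affinoid $U\subseteq\overline X_m$, there is some $\eta_U>0$ such that $\max_a|\xi(\theta_x(\tau_a))|\geq\eta_U\|\xi|_{\n_{\pi_\HT(x)}}\|$ for all geometric points $x\in\tX(C')$ above $U$ and all $\xi\in\g^*\otimes C'$.
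\end{enumerate}

Fix $m_0\leq m$, and write $q:X_m\rightarrow X_{m_0}$ and $j:X_{m_0}\rightarrow X_{m_0}^*$. For an $\cO_F/\varpi$-module $N$ with an action of $K_m$ through a finite quotient, put
\[
\cF(N)\coloneqq j_!q_*N\otimes_{\cO_F/\varpi}\cO^{\flat+}/\varpi\;.
\]

\begin{lem}\label{lem:affinoid}
The map $H^i_c(X_m,N)\rightarrow H^i(X_{m_0}^*,\cF(N))$ is an almost isomorphism. If $V\subseteq X_{m_0}^*$ is an affinoid open subset, then $H^i(V,\cF(N))$ is almost zero for $i>n$.
\end{lem}
\begin{proof}
The functor $\cF$ is exact, and the spaces involved are qcqs of finite cohomological dimension, see \cite[\S2.8]{Hub}. Resolving $N$ by free modules over a finite quotient $K_m/K_{m'}$ and replacing $m$ by $m'$, we may thus assume that $N=\cO_F/\varpi$. The first assertion is then the primitive comparison theorem \cite[Thm.\ 3.13]{Survey}.

For the second, apply the long exact sequence for the boundary to the preimage of $V$ in $X_m^*$. This reduces us to showing that $H^i(V',\cO^+/p)$ is almost zero for any affinoid $V'$ and $i>e\coloneqq\dim V'$. By Noether normalisation, $V'$ is finite over a polydisc of dimension $e$, which we embed into $\T^e$ as a rational subset. The pullback of $\T_\infty^e$ to $V'$ is finite over an affinoid perfectoid space, so its diamond is affinoid perfectoid by \cite[Thm.\ 10.11]{BS}. It is a $\Z_p^e$-torsor over $V'$, and $\Z_p^e$ has cohomological dimension $e$.
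\end{proof}

Now let $S=\Spa(R,R^\circ)$ be an affinoid perfectoid space over $C$ and let $\chi:L\rightarrow1+R^{\flat\circ\circ}$ be a continuous character. Put $\xi\coloneqq\log\chi^\sharp\in\g^*\otimes R$ and $\Lambda\coloneqq R^{\flat\circ}/\varpi$. For $m$ large in terms of $\varpi$, we obtain a local system $\Lambda(\chi_m)$ of rank one on $X_m$. We abbreviate $\cF_{\varpi,m}\coloneqq\cF(\Lambda(\chi_m))$. The next lemma is a version of the principle of non-stationary phase.

\begin{lem}\label{lem:phase}
Let $V\subseteq X_{m_0}^*$ be a quasicompact open subset. Assume that there is some $\eta>0$ with $\|\xi(s)|_{\n_{\pi_\HT(x)}}\|\geq\eta$ for all geometric points $(x,s)$ of $\tX\times S$ of rank one above $V$. Then the family $H^i(V,\cF_{\varpi,m})$ is negligible for each $i$.
\end{lem}
\begin{proof}
Choose a smooth toroidal compactification $\overline X_{m_0}$ with simple normal crossings boundary, and define $\cF_{\varpi,m}$ on it by the same formula. Its derived direct image on $X_{m_0}^*$ is the original sheaf, because it vanishes on the fibres above the boundary. By the \v Cech spectral sequence of a fixed finite cover, we may therefore replace $V$ by an affinoid $U\subseteq\overline X_{m_0}$ with \'etale coordinates $T_1,\dots,T_n$ in which the boundary is $T_1\cdots T_e=0$. Let $\tau_a$ be $T_a\partial/\partial T_a$ for $a\leq e$ and $\partial/\partial T_a$ otherwise. These are commuting bounded derivations of $\cO(U)$. So, for $c'$ large, $\exp(p^{c'}\sum_at_a\tau_a)$ defines an action
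\[
\mathrm{act}:U\times\BB\rightarrow U
\]
which preserves the boundary and its complement.

Put $\mathcal G\coloneqq j_!q_*\Lambda(\chi_m)$. The geometric fibres of $U\times S\rightarrow U$ are affinoid perfectoid, so $H^i(U,\cF_{\varpi,m})$ is almost isomorphic to $H^i(U\times S,\mathcal G\otimes_\Lambda\cO^{\flat+}/\varpi)$. For any $c$, the map $\mathrm{act}$ on $U\times p^{m+c}\BB$ has a section given by $t=0$. Hence this group is a direct summand of
\begin{equation}\label{eq:act}
H^i\bigl(U\times S\times p^{m+c}\BB,\;\mathrm{act}^{-1}\mathcal G\otimes_\Lambda\cO^{\flat+}/\varpi\bigr)\;.
\end{equation}
We compute \eqref{eq:act} through the projection to $U\times S$. Let $(u,s)$ be a geometric point of rank one. If $u$ lies in the boundary, the sheaf vanishes on the fibre. Otherwise, let $\cP$ be the pullback of $\tX\rightarrow X_0$ along $\mathrm{act}(u,-):\BB\rightarrow X_{m_0}\rightarrow X_0$. For every point $x\in\tX$ above $u$, the pointed torsor $(\cP,x)$ and the character $\chi(s)$ satisfy the assumptions of Proposition \ref{prop:disc} by \ref{ht2}, with constants independent of $x$ and $s$. Take $c$ and $\varpi_0$ from that proposition. The cover $q$ splits over the fibre, so our sheaf restricts to a finite direct sum of sheaves $\cP_m\times^{\chi(s)_m}\cO^{\flat+}/\varpi$, one for each point of $X_m$ above $u$. Thus $\varpi_0$ kills the cohomology of every fibre as soon as $m\geq m(\varpi)$, and \eqref{eq:act} is negligible.
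\end{proof}

\begin{thm}\label{thm:vanishing}
Let $W_0,\dots,W_z\subseteq\Q_p^{2g}$ be Lagrangian subspaces. Assume that, for every geometric point $s$ of $S$, each point of $\Fl^{\xi(s)}$ is transverse to some $W_a$. Then the family $H_i(X_m,\Lambda(\chi_m))$ is negligible for $i<n-z$.
\end{thm}
\begin{proof}
The locus $\{(y,s):y\in\Fl^{\xi(s)}\}$ is closed in $\Fl\times S$, hence quasicompact. So its image in $\Fl$ is contained in $B_0\cup\dots\cup B_z$, where $B_a$ is one of the polydiscs attached to $W_a$ in \ref{ht1}. Let $B_a'$ be a strictly larger one. Let $B''$ be the quasicompact open subset of $\Fl$ where, for every $a$, the coordinates on the $a$-th affine space have norm at least the radius of $B_a'$, the value $\infty$ being allowed. Then $B''$ and the $B_a'$ cover $\Fl$, and $B''$ is disjoint from all $B_a$. By quasicompactness, $\|\xi(s)|_{\n_y}\|$ is bounded away from zero on $B''\times S$.

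For $m_0$ large, the preimages of the $B_a'$ come from affinoids $V_a\subseteq X_{m_0}^*$, and the preimage of $B''$ comes from a quasicompact open subset $V''$. Put $V\coloneqq V_0\cup\dots\cup V_z$. All intersections of the $V_a$ are affinoid, so $H^i(V,\cF_{\varpi,m})$ is almost zero for $i>n+z$ by Lemma \ref{lem:affinoid}. By Lemma \ref{lem:phase}, the cohomology of $\cF_{\varpi,m}$ on $V''$ and on $V\cap V''$ is negligible. The Mayer--Vietoris sequence and Lemma \ref{lem:affinoid} now show that $H_c^i(X_m,\Lambda(\chi_m))$ is negligible for $i>n+z$. By comparison with singular cohomology and Poincar\'e duality, this group is $H_{2n-i}(X_m,\Lambda(\chi_m))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\chi\in\Sing(\tH_{n-j})$, let $C'$ be the untilt of $F_\chi$ over $C$, and put $z\coloneqq\dim\Fl^{\xi_\chi}$. We first show that $z\geq j$.

The Lagrangians which are not transverse to a given $W$ form a hypersurface, and the Lagrangians defined over $\Q_p$ are Zariski dense. Cutting down the dimension one step at a time, we find $W_0,\dots,W_z$ over $\Q_p$ such that the intersection $Y$ of the corresponding hypersurfaces does not meet $\Fl^{\xi_\chi}$. The set of all $\xi$ with $\Fl^\xi\cap Y\neq\emptyset$ is Zariski closed in $\g^*_C$. Choose a polynomial $h_0$ over $C$ which vanishes on this set but not at $\xi_\chi$, and let $h\in A^\sharp$ be the value of $h_0$ at the logarithm of the untilted universal character. Theorem \ref{thm:vanishing} applies to every rational subset on which $h$ is invertible. If we had $z<j$, then $h$ would vanish on $\Sing(\tH_{n-j})$ by Proposition \ref{prop:criterion}, which contradicts $h(\chi)\neq0$.

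Neither $Q_\bullet$ nor $\chi$ depends on the embedding $\overline\Q\rightarrow C$. Varying this embedding, we get $\xi_\chi\in\fS_j(C')$. They do not depend on the untilt $C$ either, and $\xi_\chi$ is the value of $\phi_\chi$ at the point of $\cX_{F_\chi}$ defined by $C'$. So any homogeneous equation of $\fS_j$, evaluated at $\phi_\chi$, is a section of a line bundle with infinitely many zeros, and hence vanishes.
\end{proof}

\section{Higgs fields on the Fargues--Fontaine curve}\label{sect:higgs}

We recall some facts from \cite[Ch.\ 6, 8]{FF}. The ring $B_{F'}$ is the completion of $W(\cO_{F'})[1/p[\pi]]$ for the multiplicative Gauss norms $|\sum p^a[x_a]|_\rho=\max_a|x_a|\rho^a$, where $0<\rho<1$. Put $P_{F',k}\coloneqq B_{F'}^{\varphi=p^k}$ and $P_{F'}\coloneqq\bigoplus_kP_{F',k}$. Then $\cX_{F'}=\operatorname{Proj}P_{F'}$ is a Dedekind scheme with $H^0(\cO(k))=P_{F',k}$, and it remains integral after any finite extension of $\Q_p$. For $k\geq1$, every element of $P_{F',k}$ is a product of $k$ elements $\log[v]$, and $P_{F'}$ is graded factorial. Adjoining these $k$ elements $v$ shows:
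\begin{equation}\label{eq:linear}
\text{each element of $P_{F',k}$ is defined over some $F_1\subseteq F'$ with $\td(F_1/F)\leq k$.}
\end{equation}
Every vector bundle on $\cX_{F'}$ is a sum of stable bundles $\cO(\lambda)$. In particular, a globally generated bundle $\cT$ is the sum of a trivial bundle and a canonical subbundle $\cT^{>0}$ with positive slopes.

We identify $\g^*$ with $\g$ by the Killing form $(\cdot,\cdot)$. The aim of this section is the following bound for the dimension of a Hitchin fibre.

\begin{prop}\label{prop:hitchin}
Let $\phi\in\g\otimes P_{F',1}$, and let $2s$ be the dimension of its adjoint orbit at the generic point of $\cX_{F'}$. Assume that the values at $\phi$ of all invariant polynomials on $\g$ are defined over $F_1\subseteq F'$. Then $\phi$ is defined over an intermediate field $F_2$ with $\td(F_2/F_1)\leq s$.
\end{prop}

We will produce tangent vectors to the Hitchin fibre from conjugates of $\phi$, and bound the bundle they generate using the symplectic form on the orbit. This takes two lemmas. Fix a nonprincipal ultrafilter on $\mathbb N$. For a field $F''$, let $F^*$ be the ring of bounded sequences in $F''$ modulo those tending to zero along the ultrafilter. It is again a complete algebraically closed field. A sequence in $B_{F''}$ is \emph{bounded} if it is bounded for each Gauss norm.

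\begin{lem}\label{lem:lim}
There is a $\varphi$-equivariant $B_{F''}$-algebra map $\lim$ from bounded sequences in $B_{F''}$ to $B_{F^*}$ such that $|\lim b_\nu|_\rho=\lim|b_\nu|_\rho$. If $|v_\nu-1|\leq r<1$ for all $\nu$, then $\lim\log[v_\nu]=\log[\lim v_\nu]$.
\end{lem}
\begin{proof}
For sequences in $(p[\pi])^{-e}W(\cO_{F''})$ with $e$ fixed, use the ring map $\prod_\nu W(\cO_{F''})\rightarrow W(\cO_{F^*})$; the formula for the norms is clear in this case. On any compact interval of radii, a bounded sequence is a uniform limit of such sequences. Indeed, the bounds at a smaller and at a larger radius force the terms $p^a[x_a]$ to decay exponentially in $|a|$, uniformly in $\nu$. So we can extend by continuity. The last assertion holds because the series for $\log[v_\nu]$ converges uniformly in $\nu$.
\end{proof}

For an element $\psi$ of $\g$ over any field, the formula $\omega_\psi([y,\psi],v)=(y,v)$ defines a symplectic form on $[\g,\psi]$.

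\begin{lem}\label{lem:symplectic}
Let $\Q_p\subseteq E_1\subseteq E\subseteq E^*$ be fields, and let $\cO\supseteq\Q_p$ be a discrete valuation ring with fraction field $E^*$. Let $\psi\in\g\otimes(E\cap\cO)$ be such that all invariant polynomials take values in $E_1$ at $\psi$. If $\delta,\delta':E\rightarrow E^*$ are $E_1$-linear derivations which send $E\cap\cO$ to $\cO$, then $\delta\psi$ and $\delta'\psi$ lie in $[\g_{E^*},\psi]$, and $\omega_\psi(\delta\psi,\delta'\psi)\in\cO$.
\end{lem}
\begin{proof}
We first check that we may replace the three fields by their composita with a finite extension of $E_1$, and $\cO$ by a valuation ring above it. If the valuation is trivial on $E_1$, the resulting extension of $E\cap\cO$ is \'etale, so $\delta$ still preserves integrality. If not, some power of a uniformiser $t$ of $E$ is an element of $E_1$ times a unit, so $\delta t/t\in\cO$. A derivation with this property preserves integrality in tamely ramified extensions, and all extensions are tame as the residue characteristic is zero.

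We may thus assume that $\g$ is split over $E_1$ and that the semisimple part of $\psi$ has all its eigenvalues in $E_1$. Then $\psi$ lies in a Borel subalgebra defined over $E$. Fix a Borel subalgebra $\mathfrak t\oplus\mathfrak u$ over $E_1$. As the flag variety is proper, we can write $\psi=\Ad(g)\beta$ with $g\in\G(E\cap\cO)$ and with $\beta=\beta_{\mathfrak t}+\beta_{\mathfrak u}$ integral; here we take $\mathfrak t$ and $\mathfrak u$ to be defined over a finite extension of $\Q_p$. The element $\beta_{\mathfrak t}$ is algebraic over $E_1$. We have
\[
\delta\psi=\Ad(g)([y,\beta]+\delta\beta)\;,\qquad y\coloneqq g^{-1}\delta g\;,
\]
where $y$ and $\delta\beta$ are integral, and similarly for $\delta'$.

The affine space $\beta_{\mathfrak t}+\mathfrak u$ meets only finitely many adjoint orbits, so the orbit $\mathbb O$ of $\beta$ is defined over $\overline E_1$. Hence $\beta$ is the generic point of a subvariety of $\mathbb O\cap(\beta_{\mathfrak t}+\mathfrak u)$ over $\overline E_1$, and $\delta\beta,\delta'\beta$ are tangent to this subvariety. It is isotropic in $\mathbb O$ by \cite[Thm.\ 3.3.7, Prop.\ 1.3.30]{CG}. So $\delta\beta,\delta'\beta\in[\g,\beta]$ and $\omega_\beta(\delta\beta,\delta'\beta)=0$. We conclude that
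\[
\omega_\psi(\delta\psi,\delta'\psi)=(y,[y',\beta]+\delta'\beta)-(y',\delta\beta)\in\cO\;.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hitchin}]
Choose $F''\supseteq F'$ so large that all residue fields of the Berkovich spectrum of $F'\widehat\otimes_{F_1}F'$ embed into it over the first factor, and form $F^*$ as above. For an intermediate field $F_1\subseteq F_2\subseteq F'$, an \emph{$F_2$-tangent vector} is a section of $\g\otimes\cO(1)$ on $\cX_{F^*}$ of the form
\[
\delta\phi=\lim p^{-\nu}(\sigma_\nu\phi-\phi)\;,
\]
where the $\sigma_\nu:F'\rightarrow F''$ are isometric $F_2$-embeddings for which this sequence is bounded. Let $\cT(F_2)\subseteq\g\otimes\cO(1)$ be the subsheaf generated by all $F_2$-tangent vectors. It is a globally generated vector bundle, so its degree is nonnegative. The proposition thus follows from the next two claims.

\medskip
\noindent\textbf{Claim 1.} We have $\deg\cT(F_1)\leq s$.
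\medskip

\noindent\textit{Proof of the claim.} Given an $F_1$-tangent vector, write $\Delta_\nu\coloneqq p^{-\nu}(\sigma_\nu-1)$. The formula $\delta a=\lim\Delta_\nu a$ defines a $P_{F_1}$-linear derivation on the subring of $P_{F'}$ generated by $P_{F_1}$ and the coordinates of $\phi$. Let $E$ be the field of fractions of degree zero of this subring, and let $E_1$ and $E^*$ be the function fields of $\cX_{F_1}$ and $\cX_{F^*}$. We obtain an $E_1$-linear derivation $\delta:E\rightarrow E^*$.

We show that $\delta b$ is regular wherever $b\in E^\times$ is. Write $b=a_1/a_2$ with $a_1,a_2$ homogeneous elements of the subring, and also $b=b_1/b_2$ with $b_1,b_2\in P_{F',k}$ coprime. Computing $\Delta_\nu b$ in both ways gives
\[
a_2\,\sigma_\nu(a_2)\cdot p^{-\nu}\bigl(b_2\,\sigma_\nu(b_1)-b_1\,\sigma_\nu(b_2)\bigr)=b_2\,\sigma_\nu(b_2)\cdot(a_2\Delta_\nu a_1-a_1\Delta_\nu a_2)\;.
\]
The Gauss norms are multiplicative and preserved by $\sigma_\nu$, so the second factor on the left is bounded. Passing to the limit, we get $b_2b_2^*\,\delta b\in P_{F^*,2k}$, where $b_i^*\coloneqq\lim\sigma_\nu b_i\neq0$. Moreover, $\lim\sigma_\nu a_i=a_i$ gives $b_1^*/b_2^*=b$. Thus $b_2^*$ vanishes on the divisor of $b_2$, which is the polar divisor of $b$. As the degrees agree, $b_2^*$ is a scalar multiple of $b_2$. Hence $b_2^2\,\delta b$ has no poles, as required.

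Let $\cT\subseteq\g\otimes\cO(1)$ be generated by $\cT(F_1)$ and the sections $[y,\phi]$ for $y\in\g$. At each closed point of $\cX_{F^*}$, we can apply Lemma \ref{lem:symplectic} to $\psi=\phi/t$, where $t\in P_{F_1,1}$ does not vanish at that point. It shows that $\cT$ has generic fibre $[\g,\phi]$ and that $\omega_\phi$ has no poles on $\cT(F_1)$. It has none on $\cT$ either, since $\omega_\phi([y,\phi],v)=(y,v)$. So $\omega_\phi$ gives an injection $\cT\rightarrow\cT^\vee\otimes\cO(1)$ of bundles of rank $2s$, whence $\deg\cT\leq s$. The quotient $\cT/\cT(F_1)$ is globally generated, so it has nonnegative degree. This proves Claim 1.

\medskip
\noindent\textbf{Claim 2.} If $\phi$ is not defined over $F_2$, there is a field $F_2\subseteq F_3\subseteq F'$ with $\td(F_3/F_2)\leq1$ and $\deg\cT(F_3)<\deg\cT(F_2)$.
\medskip

\noindent\textit{Proof of the claim.} Write $\phi=\log[\chi]$, and call $\max_a|\chi'(y_a)-1|$ the \emph{size} of a section $\log[\chi']$. The Berkovich spectrum of $F'\widehat\otimes_{F_2}F'$ is connected by \cite[Lem.\ 14.6]{ECD}. On it, the continuous function $\max_a|\chi(y_a)\otimes1-1\otimes\chi(y_a)|$ vanishes at the diagonal point. It does not vanish everywhere, because an element of $F'\setminus F_2$ can be translated by any small element of $F_2$ under an isometric $F_2$-embedding. So every small positive real number is the size of some $\sigma\phi-\phi$. Taking sizes $r^{p^\nu}$, we obtain an $F_2$-tangent vector of size $r$ for each $0<r<1$. The sections of a trivial bundle form a finite-dimensional $\Q_p$-vector space, on which the size is locally constant away from zero and so takes only countably many values. Hence $\cT(F_2)^{>0}\neq0$.

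Choose $y\in L$ such that $(y,-):\cT(F_2)^{>0}\rightarrow\cO(1)$ is nonzero. Since $\cX_F$ has infinitely many closed points, we can choose one, say $x$, such that this map is surjective at the point above $x$. In the untilts defined by $x$, adjoin the value of $(y,\phi)$ at $x$ to $F_2^\sharp$, and let $F_3$ be the tilt of the completed algebraic closure. For any $F_3$-embedding $\sigma$, the section $(y,\sigma\phi-\phi)$ vanishes at $x$, so it is a $\Q_p$-multiple of a fixed element of $P_{F,1}$ with divisor $x$. The same then holds for $(y,\delta\phi)$, for every $F_3$-tangent vector $\delta\phi$. Therefore $\cT(F_3)^{>0}$ is a proper subsheaf of $\cT(F_2)^{>0}$. A nonzero quotient of a bundle with positive slopes has positive degree, which proves Claim 2.
\end{proof}

\section{Bounds for completed homology}\label{sect:appl}

By Remark \ref{rem:small}, we may assume that $\Gamma$ is small. By Lemma \ref{lem:growth} and the spectral sequence $H_a(K_m,\tH_b)\Rightarrow H_{a+b}(X_m,\F_p)$, the bounds for Betti numbers follow from the bounds for $\dim\tH_b$ with $b\leq i$. Assuming that $\tH_i\neq0$, we use Proposition \ref{prop:dim} to fix $\chi\in\Sing(\tH_i)$ with
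\[
\dim\tH_i\leq\td(F_\chi/F)\;,
\]
and we put $j\coloneqq n-i$. By Theorem \ref{thm:D}, the Higgs field $\phi\coloneqq\phi_\chi$ takes values in $\fS_j$. Note that $\phi$ is not defined over any complete algebraically closed field between $F$ and $F_\chi$ other than $F_\chi$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $r$ be the absolute rank of $\g$, let $\xi\in\fS_j$, and let $\mathcal B^\xi$ be the variety of Borel subalgebras containing $\xi$. It surjects onto $\Fl^\xi$, so the orbit of $\xi$ has dimension $d-r-2\dim\mathcal B^\xi\leq d-r-2j$ by the dimension formula for Springer fibres. As $j\geq1$, the image of $\fS_j$ in $\g/\!/\G$ lies in the discriminant locus, which has dimension $r-1$. Each fibre of $\g\rightarrow\g/\!/\G$ is a finite union of orbits, so $\dim\fS_j\leq d-2j-1$.

Fix an untilt $C$ of $F$, and let $C_1\subseteq F_\chi^\sharp$ be the completed algebraic closure of $C(\xi_\chi)$. The logarithm maps $1+\m_{C_1}$ onto $C_1$, and its kernel consists of roots of unity. So $\chi$ takes values in $C_1^\flat$, which means that $C_1^\flat=F_\chi$. Thus $\td(F_\chi/F)\leq\dim\fS_j$, which is the assertion for $\F_p$.

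For $M\coloneqq\varprojlim_mH_i(\Gamma(p^m),\Z_p)$, the module $M/p$ embeds into $\tH_i$. It remains to recall that the codimension of $M$ over $\Z_p[\![K]\!]$ is at least that of $M/p$ over $\F_p[\![K]\!]$. This is clear if $M$ is killed by a power of $p$, it follows from Nakayama's lemma for the Ext groups if $M$ is $p$-torsionfree, and the general case is an extension of these two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first check that, on the compact dual of an irreducible classical domain, the zero locus of a nonzero element $\xi$ of the Lie algebra has codimension at least the real rank. By semicontinuity, we may assume that the line through $\xi$ lies in the closed orbit, so that $\xi$ is a highest root vector.
\begin{enumerate}[label=(\roman*)]
\item For the Grassmannian of $a$-planes in $(a+b)$-space, $\xi$ has rank one. A stable plane contains its image or lies in its kernel, so the codimension is $\min(a,b)$.
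\item For the Lagrangian Grassmannian of $\mathrm{Sp}_{2g}$, a stable Lagrangian contains the image of $\xi$, which is a line. So the codimension is $g$.
\item For a quadric of dimension at least $3$, a stable line lies in the kernel of $\xi$. This kernel has codimension $2$ and is not totally isotropic, so the codimension is $2$.
\item For the maximal isotropic subspaces of $\mathrm{SO}_{2g}$ with $g\geq4$, a stable subspace meets the image of $\xi$, which is a plane. So the codimension is at least $g-2\geq\lfloor g/2\rfloor$.
\end{enumerate}

Suppose that $\phi\neq0$, and decompose it according to the absolutely simple factors of $\g$ over a finite Galois extension of $\Q_p$. In case (1), some component is nonzero. The Galois group of $\Q$ permutes the factors transitively, so in some conjugate of $\Fl$ this component acts on a factor of real rank greater than $i$. In case (2), the Galois group of $\Q_p$ permutes the factors transitively and fixes $\phi$, so all components are nonzero. In either case, at the generic point of the curve, $\phi$ has a zero locus of codimension greater than $i$ on some conjugate of $\Fl$. This contradicts $\phi\in\fS_{n-i}$. Hence $\phi=0$ and $F_\chi=F$, so $\dim\tH_i=0$.
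\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Choose a finite Galois extension $\mathbb K/\Q_p$ with $\g_{\mathbb K}\cong\mathfrak{sl}_N^f$, and let $\phi_\sigma$ for $1\leq\sigma\leq f$ be the components of $\phi$. Each $\phi_\sigma$ acts on some conjugate of $\Fl\cong\mathbb P^{N-1}$. So, at the geometric generic point, each $\phi_\sigma$ has an eigenspace of dimension at least $j+1=N-i$.

Let $\mu_{\sigma,1},\mu_{\sigma,2},\dots$ be the invariant factors of $\phi_\sigma$ at the generic point, beginning with the minimal polynomial. Put $q_{\sigma,a}\coloneqq\mu_{\sigma,a}/\mu_{\sigma,a+1}$ and $\ell_{\sigma,a}\coloneqq\deg q_{\sigma,a}$. Then the characteristic polynomial of $\phi_\sigma$ is $\prod_aq_{\sigma,a}^a$, its orbit has dimension $N^2-\sum_aa^2\ell_{\sigma,a}$, and $\ell_{\sigma,e}\geq1$ for some $e\geq N-i$.

As $q_{\sigma,a}$ is a monic factor of the characteristic polynomial and the curve is normal, its $k$-th coefficient lies in $\mathbb K\otimes P_{F_\chi,k}$. The group $\operatorname{Gal}(\mathbb K/\Q_p)$ permutes these coefficients up to sign, since every automorphism of $\mathfrak{sl}_N$ is inner up to $\xi\mapsto-\xi^t$. So their $\mathbb K$-span, for fixed $k$, has a basis in $P_{F_\chi,k}$. The dimension of this span is at most the number of pairs $(\sigma,a)$ with $\ell_{\sigma,a}\geq k$. For $k=1$ we may subtract $f$, because each $\phi_\sigma$ has trace zero. By \eqref{eq:linear}, all characteristic polynomials are thus defined over a field $F_1$ with
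\[
\td(F_1/F)\leq\sum_\sigma\Bigl(\sum_a\binom{\ell_{\sigma,a}+1}{2}-1\Bigr)\;.
\]
Proposition \ref{prop:hitchin} now gives
\[
\td(F_\chi/F)\leq\frac12\sum_\sigma\Bigl(N^2-2+\sum_a\ell_{\sigma,a}(\ell_{\sigma,a}+1-a^2)\Bigr)\;.
\]
Fix $\sigma$ and $e\geq N-i\geq2$ with $\ell\coloneqq\ell_{\sigma,e}\geq1$. The terms of the inner sum with $a\neq e$ add up to at most $(N-e\ell)^2$. Using $N\geq e\ell$ and $e^2\ell\geq\ell+2$, we find
\[
(N-e)^2-(N-e\ell)^2\geq e^2(\ell-1)^2\geq(\ell-1)(\ell+2-e^2)=\ell(\ell+1-e^2)-(2-e^2)\;.
\]
So the inner sum is at most $(N-e)^2+2-e^2$, and $\sigma$ contributes at most $N(N-e)\leq Ni$. Hence $\dim\tH_i\leq fNi$. The bound for the Betti numbers follows, as $[\Gamma:\Gamma(p^m)]\asymp p^{mf(N^2-1)}$.
\end{proof}

\begin{ex}
The same method applies to other groups. For $\G=\mathrm{Sp}_4$ and $i=2$, the element $\phi\in\mathfrak{so}_5$ is not regular. So its orbit has dimension at most $6$, and its characteristic polynomial is $T^3(T^2-a)$ or $T(T^2-a)^2$ for some $a\in P_{F_\chi,2}$. By \eqref{eq:linear} and Proposition \ref{prop:hitchin}, we get $\dim\tH_2\leq2+3$. For Siegel threefolds, this means that
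\[
\dim_{\F_p}H^2(\Gamma(p^m),\F_p)\ll[\Gamma:\Gamma(p^m)]^{1/2}\;.
\]
\end{ex}

\begin{thebibliography}{DdSMS99}

\bibitem[AW13]{AW} K.~Ardakov and S.~Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann.\ of Math.\ 178 (2013).

\bibitem[BR22]{BR} L.~Berger and S.~Rozensztajn, \emph{Decompletion of cyclotomic perfectoid fields in positive characteristic}, Ann.\ H.\ Lebesgue 5 (2022).

\bibitem[Ber90]{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer.\ Math.\ Soc., 1990.

\bibitem[BSS18]{BSS} B.~Bhatt, C.~Schnell and P.~Scholze, \emph{Vanishing theorems for perverse sheaves on abelian varieties, revisited}, Selecta Math.\ 24 (2018).

\bibitem[BS22]{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann.\ of Math.\ 196 (2022).

\bibitem[BW00]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer.\ Math.\ Soc., 2000.

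\bibitem[CE12]{CE} F.~Calegari and M.~Emerton, \emph{Completed cohomology---a survey}, in: Non-abelian fundamental groups and Iwasawa theory, Cambridge Univ.\ Press, 2012.

\bibitem[CS17]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann.\ of Math.\ 186 (2017).

\bibitem[CG97]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[DdSMS99]{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ.\ Press, 1999.

\bibitem[DPS23]{DPS} G.~Dospinescu, V.~Pa\v{s}k\={u}nas and B.~Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, arXiv:2201.12922.

\bibitem[Fal05]{Fal} G.~Faltings, \emph{A $p$-adic Simpson correspondence}, Adv.\ Math.\ 198 (2005).

\bibitem[FF18]{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

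\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fon26]{Fong} H.~L.~Fong, \emph{Higgs bundles on the Fargues--Fontaine curve}, arXiv:2606.06092.

\bibitem[Gin01]{Gin} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math.\ J.\ 109 (2001).

\bibitem[GL87]{GL} M.~Green and R.~Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent.\ Math.\ 90 (1987).

\bibitem[HJ23]{HJ} D.~Hansen and C.~Johansson, \emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures}, J.\ Lond.\ Math.\ Soc.\ 108 (2023).

\bibitem[Hau26]{Hau} M.~Hauck, \emph{Locally analytic representations in mixed characteristic via stacks}, arXiv:2609.28141.

\bibitem[Hub96]{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

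\bibitem[LP26]{LP} K.-W.~Lan and L.~Pan, \emph{Some vanishing results for the rational completed cohomology of Shimura varieties}, arXiv:2603.27932.

\bibitem[Lau88]{Lau} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math.\ J.\ 57 (1988).

\bibitem[LvO96]{LvO} H.~Li and F.~van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.

\bibitem[Mar14]{Mar} S.~Marshall, \emph{Endoscopy and cohomology growth on $U(3)$}, Compos.\ Math.\ 150 (2014).

\bibitem[MS19]{MS} S.~Marshall and S.~W.~Shin, \emph{Endoscopy and cohomology in a tower of congruence manifolds for $U(n,1)$}, Forum Math.\ Sigma 7 (2019).

\bibitem[Pan22]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math.\ Pi 10 (2022).

\bibitem[Pan26]{PanH} L.~Pan, \emph{Completed cohomology of Hilbert modular varieties below middle degree}, arXiv:2609.27310.

\bibitem[Por]{Por} G.~Porat, \emph{Solid locally analytic representations in mixed characteristic}, preprint.

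\bibitem[RC22a]{RC1} J.~E.~Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid spaces}, arXiv:2205.02016.

\bibitem[RC22b]{RC2} J.~E.~Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[SX91]{SX} P.~Sarnak and X.~Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math.\ J.\ 64 (1991).

\bibitem[Sch12]{Perf} P.~Scholze, \emph{Perfectoid spaces}, Publ.\ Math.\ IH\'ES 116 (2012).

\bibitem[Sch13]{Survey} P.~Scholze, \emph{Perfectoid spaces: a survey}, in: Current developments in mathematics 2012, Int.\ Press, 2013.

\bibitem[Sch15]{Torsion} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann.\ of Math.\ 182 (2015).

\bibitem[Sch17]{ECD} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[Sor26]{Sor} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units}, arXiv:2602.08856.

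\end{thebibliography}

\end{document}
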